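\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\M}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\PP}{{\bf P}}
\newcommand{\CC}{{\bf C}}
\newcommand{\EE}{\mathbb E}
\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\ch}{ch}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{On self-associated sets of points and the Chow ring of $\M_{10}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the rational Chow ring of the moduli space of curves of genus $10$ is generated by the $\kappa$ classes. This was known in genus at most $9$, and it is false in genus $12$. In place of a Mukai model for the general curve we use its canonical divisors, which are self-associated sets of $18$ points in $\PP^8$. This works off the K3 divisor. On that divisor we show that every curve without a $g^1_5$ or a $g^2_8$ is a linear section of the $G_2$ Grassmannian in $\PP^{13}$.
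\end{abstract}

\maketitle

\section{Introduction}

A set of $2n+2$ points in $\PP^n$ is \emph{self-associated} if its coordinate vectors can be chosen to be the columns of a matrix whose rows span a Lagrangian subspace of $\CC^{2n+2}$, for the standard quadratic form. These sets go back to Castelnuovo and Coble; see \cite{DO}, \cite{EP}. We write $\mathcal A_n$ for their moduli space. By the residue theorem, a transversal hyperplane section of a canonical curve of genus $g$ is self-associated in $\PP^{g-2}$.

Petrakiev \cite{Pe} showed that general self-associated sets in $\PP^5$ and $\PP^6$ are linear sections of the homogeneous varieties that Mukai used for curves of genus $7$ and $8$. In genus $10$ the general curve has no such model. R\'ios Ortiz, who settled the conjectures of \cite{Pe}, found that in this genus the points themselves determine the curve.

\begin{theorem}[{\cite[Theorem C]{RO}}]\label{thm_RO}
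Let $\EE$ be the Hodge bundle on $\M_{10}$. The hyperplane section map $\PP(\EE)\dashrightarrow\mathcal A_8$ is birational.
\end{theorem}

Explicit models of curves are the main tool for computing the rational Chow ring $A^*(\M_g)$. This ring contains the tautological ring $R^*(\M_g)$, generated by the classes $\kappa_i$. The two rings are equal for $g\le 9$, by work of Mumford ($g=2$), Faber ($g=3,4$), Izadi ($g=5$), Penev--Vakil ($g=6$) and Canning--Larson ($g=7,8,9$); see \cite{CL1}. They differ for $g=12$ \cite{vZ}. The cases $g=10,11$ were left open (see \cite{CL2}). We settle the first of them.

\begin{theorem}\label{thm_main}
$A^*(\M_{10})=R^*(\M_{10})$.
\end{theorem}

Faber's computation of the tautological ring \cite{Fa} now gives:

\begin{cor}
The ring $A^*(\M_{10})$ is generated by $\kappa_1,\kappa_2,\kappa_3$. It is Gorenstein, and its graded pieces have dimensions $1,1,2,3,4,3,2,1,1$.
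\end{cor}

A birational model does not control Chow groups, so the proof has to account for every curve. In genus $10$ the Wahl map
$$\Phi_C:\wedge^2H^0(K)\longrightarrow H^0(3K)$$
is a map between spaces of dimension $45$. By Cukierman--Ulmer \cite{CU} (see also \cite{FP}), the locus $\cK$ where it is not bijective is an irreducible divisor, the closure of the locus of curves on K3 surfaces. Let $\cZ$ be the locus of curves with a $g^1_5$ or a $g^2_8$. We treat the three strata
$$U=\M_{10}\setminus(\cK\cup\cZ),\qquad \cK\setminus\cZ,\qquad \cZ$$
in turn. Over $U$ we strengthen Theorem \ref{thm_RO} to an open immersion that includes all nonreduced canonical divisors. On $\cK\setminus\cZ$ we prove the following analogue of Mukai's theorems in genus $7,8,9$. For the general member of $\cK$ it is due to Mukai \cite{Mu1}.

\begin{theorem}\label{thm_G2}
Let $C$ be a curve of genus $10$ with no $g^1_5$ and no $g^2_8$. If $\Phi_C$ is not bijective, then the canonical model of $C$ is a transversal linear section of the $G_2$ Grassmannian $X\subset\PP^{13}$.
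\end{theorem}

On $\cZ$ we combine the results of Canning--Larson on Hurwitz spaces with models of the remaining curves on rational surfaces.

\subsubsection*{Notation and conventions.}
We work over $\CC$, and Chow groups have rational coefficients. Thus finite gerbes and coarse spaces do not change them, and proper surjections induce surjections. Projective bundles parametrize lines. We write $\M=\M_{10}$, and $\M^r_d$ for the locus of curves with a $g^r_d$. The universal curve and its pullbacks are denoted $\pi:\cC\to\M$, with relative canonical class $K$.

A class on an open subset of $\M$ is \emph{tautological} if it is restricted from $R^*(\M)$. The Chern classes of the bundles $\pi_*\omega_\pi^{k}$ are tautological. So are the pushforwards from $\cC^n$ of polynomials in the canonical classes and the diagonals \cite{Fa}.

Line bundles on curves are written additively, and $N_C$ is the normal bundle of the canonical curve. By Riemann--Roch, if $h^0(N)\ge r+1$ and $h^1(N)\ge s\geq 1$, then $C\in\M^r_{10+r-s}$.

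\section{Cycles on the three strata}

\subsection{The case of a bijective Wahl map}\label{sec_U}

We use two facts from \cite{Wa}. If $C$ is not hyperelliptic, then $H^0(N_C(-1))/H^0(K)^*$ is dual to the cokernel of $\Phi_C$. If $C$ is general of genus $10$, with canonical ring $R$, then $T^1(R)_j=0$ for $j<0$ and $T^2(R)_j=0$ for $j\le-2$.

Let $P=\PP(\EE|_U)$, which has dimension $36$. For $(C,[\omega])\in P$ put $\Gamma=\operatorname{div}\omega$. A \emph{framing} is a pair $(t,u)$ of the following kind. The element $t$ generates the algebra $\cO_\Gamma$, so that $\cO_\Gamma=\CC[t]/(f)$ with $f$ monic of degree $18$. The element $u$ generates $K|_\Gamma$ and satisfies
$$\sum\Res\frac{g\,u^2}{\omega}=\sum\Res\frac{g\,dt}{f}\qquad\text{for all }g\in\cO_\Gamma .$$
Both functionals generate the dualizing module of $\Gamma$. So, given $t$, such a $u$ exists and is unique up to a sign at each point of $\Gamma$. We identify $(\omega,t,u)$ with $(c^2\omega,t,cu)$. The stack $P'$ of framed pairs is smooth and separated over $P$, and has dimension $54$.

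Let $\mathcal S$ be the variety of pairs $(f,W)$, where $f$ is monic of degree $18$ and $W\subset\CC[t]/(f)$ is Lagrangian for the form $\sum\Res(gh\,dt/f)$. It is smooth of dimension $18+36=54$. The residue theorem gives a morphism
$$\sigma:P'\longrightarrow\mathcal S,\qquad W=\{s|_\Gamma/u:\ s\in H^0(K)\}.$$
The pair $(f,W)$ records the self-associated scheme $\Gamma\subset\PP^8$.

\begin{theorem}\label{thm_U}
Every class in $A^*(U)$ is tautological.
\end{theorem}

{\it Proof of Theorem \ref{thm_U}.} We first compare $P'$ with $\mathcal S$.

\begin{lemma}\label{lem_open}
The morphism $\sigma$ is an open immersion.
\end{lemma}

\begin{proof}
An automorphism of a framed pair is the identity on $\Gamma$. Since $C$ is neither hyperelliptic nor bielliptic, it is trivial by Riemann--Hurwitz. So $P'$ is a separated algebraic space.

A tangent vector killed by $d\sigma$ gives a first order deformation of $C\subset\PP^9$ that keeps $\Gamma\subset\PP^8$ fixed. This is a section of $N_C(-1)$. As $\Phi_C$ is surjective, the section comes from a projective transformation fixing $\PP^8$ pointwise, and the tangent vector is zero. Hence $\sigma$ is \'etale.

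Next, the fibre through a general point of $P'$ is a single point. This is the content of Theorem \ref{thm_RO}, and we recall the argument. Let $A=R/\omega R$. The sequence $0\to R(-1)\to R\to A\to0$ and the vanishings above give $T^1(R,A)_j=0$ for $j<0$. By the Zariski--Jacobi sequence, the negative part of $T^1(A)$ is at most one-dimensional and lies in degree $-1$. A second point of the fibre gives a canonical ring $R'$ with $R'/\omega'R'=A$. Both $R$ and $R'$ are nontrivial graded deformations of $A$ over a line. So both are the universal deformation of negative weight \cite[Appendix]{Lo}. Thus $R\cong R'$ compatibly with $A$, and the two framed pairs are isomorphic.

The number of points in the fibres of a separated \'etale map is lower semicontinuous. Hence $\sigma$ is injective.
\end{proof}

Let $\mu=(m_1,\dots,m_k)$ be a partition of $18$. Let $P_\mu$ be the stack of $(C,[\omega],p_1,\dots,p_k)$ with $C\in U$, the $p_i$ distinct, and $\operatorname{div}\omega=\sum m_ip_i$. The images of the $P_\mu$ stratify $P$.

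\begin{lemma}\label{lem_strata}
The stack $P_\mu$ is smooth of pure dimension $18+k$, and $A^d(P_\mu)=0$ for $d>0$. It is irreducible if some $m_i$ equals $1$.
\end{lemma}

\begin{proof}
Put $f_\mu=\prod(t-i)^{m_i}$. Let $G_\mu$ be the group of isometries $g\mapsto v\varphi(g)$ of $\CC[t]/(f_\mu)$, modulo $\pm1$, where $v$ is a unit and $\varphi$ is an algebra automorphism fixing each point. The framings with $f=f_\mu$ form a $G_\mu$-torsor $P'_\mu\to P_\mu$. By Lemma \ref{lem_open}, $P'_\mu$ is an invariant open subset of the variety of Lagrangian subspaces of $\CC[t]/(f_\mu)$. That variety has two components, each of dimension $36$. Since $\dim G_\mu=18-k$, the dimension of $P_\mu$ is as stated. If $m_i=1$, the sign change at the $i$-th point exchanges the two components, so $P_\mu$ is irreducible.

The identity component $G^0_\mu$ is solvable. Its characters are rationally generated by its actions on the cotangent lines at the multiple points. The rational Chow ring of an orthogonal Grassmannian is generated by the Chern classes of the universal subbundle. So the Chow ring of each component of the finite cover $P'_\mu/G_\mu^0$ of $P_\mu$ is generated by the cotangent classes $\psi_i$ and the Chern classes of $W$. The latter are polynomials in $\eta=c_1(\cO(-1))$ and the Chern classes of $\EE$.

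All these classes vanish, by the following computation (cf.\ \cite{Ch}). On the universal curve $K=\eta+\sum m_ip_i$. Hence
$$\psi_i=\frac{\eta}{m_i+1},\qquad \kappa_j=\eta\,\kappa_{j-1}+\sum m_i\psi_i^j .$$
In particular $\kappa_1=\bigl(18+\sum\frac{m_i}{m_i+1}\bigr)\eta$. On $U$ the Wahl map is an isomorphism between bundles with first Chern classes $9\lambda$ and $37\lambda$, so $\kappa_1=12\lambda=0$. Therefore $\eta$, the $\psi_i$ and all $\kappa_j$ with $j>0$ vanish.
\end{proof}

By excision, $A^*(P)$ is spanned by the closures of the components of the strata. These have codimension $18-k\le17$. Since $P$ is a $\PP^9$-bundle over $U$, it follows that $A^d(U)=0$ for $d\ge9$.

Let $a\in A^d(U)$ with $d\le8$. Its pullback to $P$ is a combination of closures of strata with $k\ge10$. Such a partition has a part equal to $1$, so its stratum is irreducible. Let $m_1,\dots,m_r$ be the parts greater than $1$. In $P\times_\M\cC^r$, consider the locus where $\omega$ vanishes on $\sum_{i\le r}m_ip_i$. It is the zero locus of a section of a bundle of rank $\sum_{i\le r}m_i$. It is finite over $P$, and its image lies in the union of the stratum $\mu$ and strata with fewer parts. So it has the expected dimension, and the top Chern class pushes forward to a positive multiple of the closure of the stratum $\mu$.

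That closure, and hence the pullback of $a$, is therefore a polynomial in $\eta$ and the $\kappa_j$. Multiplying by $\eta^9$ and pushing forward to $U$ shows that $a$ is tautological. \hfill$\Box$

\subsection{The case of the K3 divisor}\label{sec_K}

We collect the facts we need about $G_2$ (see \cite{Mu1}, \cite{Te}). Let $\dim V=7$. A form $\tau\in\wedge^3V^*$ is \emph{nondegenerate} if it lies in the open $GL(V)$-orbit. The degenerate forms make up the dual variety of $G(3,V)$. That is, $\tau$ is degenerate if and only if $\tau(V_3,V_3,\cdot)=0$ for some $3$-dimensional $V_3\subset V$.

Fix a nondegenerate $\tau$. The stabilizer of the line $\CC\tau$ is $G=G_2$ times the scalars. The kernel of the contraction $\wedge^2V\to V^*$ is the Lie algebra $\fg$, and $\fg^*=\wedge^2V^*/V$. The variety
$$X=G(2,V)\cap\PP(\fg)\subset\PP^{13}$$
is the orbit of the long root vectors. It is an arithmetically Cohen--Macaulay fivefold of degree $18$, with $K_X=\cO(-3)$. The quadrics containing it form the representation $\Sym^2V$. Its transversal sections by a $\PP^9$ are canonical curves of genus $10$, and they lie in $\cK$.

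Identify $\fg^*$ with $\fg$. A hyperplane $a$ is tangent to $X$ at $x$ exactly when $[a,x]=0$. So the dual variety $X^\vee$ is defined by the invariant sextic $F$ whose restriction to a Cartan subalgebra is the product of the long roots. By biduality, a smooth point $a\in X^\vee$ is tangent to $X$ at a single point $\gamma(a)$, and $\gamma(a)$ is the tangent hyperplane to $X^\vee$ at $a$. We also need:
\begin{equation}\label{eq_sing}
\text{every point of $\Sing X^\vee$ is the image of a decomposable vector of $\wedge^2V^*$.}
\end{equation}
Indeed, $F$ and the Killing form generate the invariants, so $dF\ne0$ at regular elements \cite{Ko}. The non-regular elements with $F=0$ form the closure of the set of conjugates of the wall of a long root. Such a wall is spanned by the image of $x\wedge y$, where $x,y\in V^*$ have opposite nonzero weights. The images of decomposable vectors form a closed set, because no nonzero contraction of $\tau$ is decomposable. This proves \eqref{eq_sing}.

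Finally, Bertram--Ein--Lazarsfeld \cite[Theorem 2]{BEL} proved that if $\operatorname{Cliff}C\ge3$ and $\deg L\ge4g+1-3\operatorname{Cliff}C$, then the Gaussian map of $K$ and $L$ is surjective. Equivalently, $H^0(N_C\otimes L^{-1})=0$. A curve $C\notin\cZ$ has Clifford index $4$, so the bound is $\deg L\ge29$. Thus for $C\notin\cZ$,
\begin{equation}\label{eq_BEL}
\text{$N_C^*(2)$ has no nonzero map to a line bundle of degree at most $7$.}
\end{equation}

Let $\Xi\subset G(\PP^9,\PP^{13})$ be the open set of subspaces transversal to $X$. The following is a precise form of Theorem \ref{thm_G2}.

\begin{theorem}\label{thm_K}
Over $\M\setminus\cZ$, the map $\Xi/G\to\cK$ is finite and surjective.
\end{theorem}

\begin{cor}\label{cor_K}
Every class on $\M\setminus\cZ$ supported on $\cK$ is tautological.
\end{cor}

{\it Proof of Theorem \ref{thm_K}.} The complement of $\Xi$ is irreducible, being the image of a bundle of Schubert varieties over $X$. It meets a general line of the Grassmannian, since a pencil of hyperplane sections of a K3 surface has singular members. So it is a hypersurface, and $\Xi$ is affine.

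Bott's theorem gives $H^j(T_X(-i))=0$ for $1\le i\le4$ and $j\le i$. By the Koszul complex, $H^0(T_X|_C)=\fg$ for each transversal section $C$. Hence $G$ acts on $\Xi$ with finite stabilizers, and $[\Xi/G]\to\M$ is unramified. So $\mathcal G=\Xi/G$ is a normal affine variety of dimension $40-14=26$, quasi-finite and dominant over the coarse space of $\cK$.

Let $\overline{\mathcal G}$ be the normalization of that coarse space in the function field of $\mathcal G$. By Zariski's main theorem, $\mathcal G$ is open in $\overline{\mathcal G}$. Since $\mathcal G$ is affine, its complement has pure dimension $25$. We must show that each component of the complement lies over $\cZ$. This reduction allows us to discard any family of curves of dimension at most $24$.

\begin{lemma}\label{lem_W}
The curves $C\notin\cZ$ with $W^1_6(C)$ infinite form a family of dimension at most $24$.
\end{lemma}

\begin{proof}
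Consider the pairs $(C,A)$ with $C\notin\cZ$ and $A\in W^1_6(C)$. If $A$ is not isolated, its Petri map is not injective, so $h^0(2A)\ge4$. Then the cover $C\to\PP^1$ lifts to a map to the Hirzebruch surface ${\bf F}_2$, whose image misses the negative section and is not a section.

If this map is not birational onto its image, the cover is composite. Composite covers depend on at most $23$ parameters, by a count of branch points. The birational maps form an irreducible Severi variety of dimension $33$ \cite{Ty}. They give an irreducible family $\mathcal H$ of pairs, of dimension at most $33-7=26$.

The curves with a $g^1_6$ violating the Petri condition include a divisor of $\M$ \cite[Theorem 2]{EH}, while $\cZ$ has codimension $2$ (see Section \ref{sec_Z}). So $\mathcal H$ has dimension $26$ and is generically finite over its image. The pairs with $A$ not isolated therefore form a family of dimension at most $25$, with positive-dimensional fibres over $\M$.
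\end{proof}

The next lemma follows Mukai's method in genus $8$ \cite{Mu2}. The bundles in it also appear in \cite{FP}, and $3$-forms on K3 surfaces of Picard rank one are analyzed in \cite{BKM}.

\begin{lemma}\label{lem_E}
Let $C\notin\cZ$, and let $E$ be a semistable bundle of rank $2$ on $C$ with $\det E=K$ and $h^0(E)\ge7$. Then $H=H^0(E)$ has dimension $7$ and generates $E$. Suppose moreover that $W^1_6(C)$ is finite, and let $J=\ker(\wedge^2H\to H^0(K))$. Then:
\begin{enumerate}
\item $\PP(J)\cap G(2,H)$ is finite, and $\wedge^2H\to H^0(K)$ is surjective;
\item a nonzero $\tau_0\in\wedge^3H$ whose contractions all lie in $J$ is nondegenerate.
\end{enumerate}
\end{lemma}

\begin{proof}
A line subbundle $N\subset E$ has degree at most $9$, and
$$7\le h^0(E)\le h^0(N)+h^0(K-N)=2h^0(N)+9-\deg N .$$
As $C\notin\cZ$, we have $h^0(N)\le1,2,3$ for $\deg N\le5,8,9$ respectively. It follows that $\deg N\le6$. It also follows that if $h^0(N)\ge2$, then $N$ is a $g^1_6$ and both inequalities are equalities.

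A point of $\PP(J)\cap G(2,H)$ is a pencil of sections generating a line subbundle. Such a point exists, since $\dim G(2,H)\ge10$ and $J$ has codimension at most $10$. So $E$ contains some $A\in W^1_6$, we have $h^0(E)=7$, and $H\to H^0(K-A)$ is onto. Both $A$ and $K-A$ are base point free, so $H$ generates $E$.

(1) Suppose two distinct subbundles are isomorphic to $A$. Then $A\oplus A\to E$ is injective, and it drops rank somewhere because $12<18$. Some nonzero map $A\to E$ then has a zero, and gives a subbundle of degree at least $7$. This is impossible. So $\PP(J)\cap G(2,H)$ injects into $W^1_6(C)$ and is finite. Hence $J$ has codimension exactly $10$.

(2) Suppose $\tau_0(V_3,V_3,\cdot)=0$ with $V_3\subset H^*$, and let $H'=V_3^\perp$, of dimension $4$. Contraction maps $V_3$ into $J\cap\wedge^2H'$. This map is not injective, since a plane would meet the quadric $G(2,H')$ in an infinite set. So $\tau_0$ involves at most six variables, and in a suitable basis it is one of
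$$e_{123},\qquad e_{123}+e_{145},\qquad e_{123}+e_{456},\qquad e_{124}+e_{135}+e_{236}.$$
In each case its contractions include the pencil $e_1\wedge\langle e_2,e_3\rangle$ of decomposable vectors. This contradicts (1).
\end{proof}

\begin{lemma}\label{lem_trans}
Let $C\notin\cZ$ be a canonical curve contained in $X$. Let $\Lambda\cong\PP^9$ be its span, and let $B\subset\fg^*$ be the $4$-dimensional space of equations of $\Lambda$. If $\PP(B)\cap\Sing X^\vee$ is finite, then $\Lambda\in\Xi$ and $X\cap\Lambda=C$.
\end{lemma}

\begin{proof}
Consider the map $\beta:B\otimes\cO_C\to N^*_{C/X}(1)$ between bundles of rank $4$ and degree $0$. If $\beta$ is injective, it is an isomorphism. Then $C$ is a smooth connected component of the connected scheme $X\cap\Lambda$, and we are done. So assume $\ker\beta\ne0$.

\emph{Step 1: some line subbundle of $\ker\beta$ maps $C$ into a plane $\Pi\subset\PP(B)$.} This is clear if $\ker\beta$ has rank at least $2$. Suppose that $\ker\beta=-N$ is a line bundle and that $C\to\PP(B)$ is nondegenerate. Then $h^0(N)\ge4$. A $g^3_{10}$ is residual to a $g^2_8$, so $\deg N\ge11$. Hence $\operatorname{coker}\beta$ has a line bundle quotient of degree at most $-11$. But $\operatorname{coker}\beta$ is a quotient of $N_C^*(1)$. Twisting by $K$ contradicts \eqref{eq_BEL}.

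\emph{Step 2: $\Pi\subset X^\vee$.} Step 1 gives a map $p\mapsto a_p\in\Pi$, with $a_p$ tangent to $X$ at $p$. It is not constant, since the centralizer of a nonzero element of $\fg$ has dimension at most $8$ and cannot contain $\Lambda$. So for general $p$ the point $a_p$ is smooth on $X^\vee$, and $\gamma(a_p)=p$. Thus $C$ is birational to its image $C'\subset\Pi$. The tangent hyperplane to $X^\vee$ at $a_p$ is $p$, and it contains $\PP(B)$. So $F|_\Pi$ vanishes doubly along $C'$. A curve of genus $10$ is not birational to a plane curve of degree at most $3$. Therefore $F|_\Pi=0$.

\emph{Step 3: $C$ lies on a surface of degree at most $9$.} Let $Y$ be the closure of $\gamma(\Pi\setminus\Sing X^\vee)$. It is unirational and contains $C$, so it is a surface. For a smooth point $a\in\Pi$ of $X^\vee$, the tangent hyperplane $\gamma(a)$ contains $\Pi$. So $Y\subset X\cap\Pi^\perp$, and this intersection is not transversal at any point of $Y$.

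A general line $\ell\subset\Pi$ misses $\Sing X^\vee$. The intersection $X\cap\ell^\perp$ is then transversal outside $\gamma(\ell)$, which has dimension at most $1$. So it is a normal connected threefold, hence integral. It spans $\ell^\perp$, because $X$ is arithmetically Cohen--Macaulay. Its hyperplane section $X\cap\Pi^\perp$ is therefore a surface of degree $18$, nonreduced along $Y$. Thus $\deg Y\le9$.

\emph{Step 4: contradiction.} Since $\deg C>\deg Y$, every hyperplane containing $C$ contains $Y$. So $Y\subset\Lambda$. Let $y\in Y$ be general, and let $Q\subset\Lambda$ be a quadric containing $C$ and $y$. A general hyperplane through $y$ cuts $Y$ in an irreducible curve of degree at most $9$ with $19$ points on $Q$. Hence $Q\supset Y$.

So the quadrics containing $Y$ have codimension at most $1$ among those containing $C$. The quadrics containing $C$ generate the rank $8$ bundle $N_C^*(2)$, while those containing $Y$ generate a subsheaf of rank at most $7$. The quotient by the saturation of this subsheaf is a nonzero bundle generated by one section. It is therefore $\cO_C$, which contradicts \eqref{eq_BEL}.
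\end{proof}

We return to the theorem. Suppose that a component of $\overline{\mathcal G}\setminus\mathcal G$ does not lie over $\cZ$. Let $z$ be a general point of it, lying over the curve $C$. Then $C\notin\cZ$, and $W^1_6(C)$ is finite by Lemma \ref{lem_W}. Take an arc through $z$ with generic point in $\mathcal G$. After base change we obtain a smooth family $\cC$ over $\CC[[t]]$, with special fibre $C$ and generic fibre $C_t=X\cap\Lambda_t$. Let $E_t$ be the restriction to $C_t$ of the dual universal subbundle of $G(2,V)$. Then $\det E_t=K$.

We have $\Lambda_t\cap G(2,V)=C_t$, and this has two consequences. First, $V^*\to H^0(E_t)$ is injective. Otherwise $\Lambda_t$ lies in the span $\PP^{14}$ of some $G(2,6)$, and meets it in dimension at least $3$. Second, $E_t$ is semistable. A quotient line bundle of degree at most $8$ would have at most two sections, so all the planes parametrized by $C_t$ would meet a fixed plane $V_2\subset V$. Then $\Lambda_t$ would lie in $\PP(V_2\wedge V)=\PP^{10}$, which meets $G(2,V)$ in dimension $6$. This is again impossible.

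By Langton's theorem, $E_t$ extends to a bundle $\mathcal E$ on $\cC$ with semistable special fibre $E$, and $\det E=K$. By Lemma \ref{lem_E}, $h^0$ equals $7$ on both fibres. So $\pi_*\mathcal E$ is a lattice in $V^*\otimes\CC((t))$ with special fibre $H=H^0(E)$. Rescale $\tau$ to a primitive vector of $\wedge^3\pi_*\mathcal E$. The contractions of its reduction $\tau_0$ lie in $J$, so $\tau_0$ is nondegenerate. We can therefore choose a basis of the lattice in which the rescaled form is the constant form $\tau$.

After a further base change, this change of basis lies in $G$ up to a scalar. So, after moving $\Lambda_t$ by $G$, the inclusion $C_t\subset X$ extends to a morphism $\cC\to X$. By Lemma \ref{lem_E}(1) it embeds $C$ as a canonical curve. The span $\Lambda$ of $C$ is the limit of $\Lambda_t$, and its space of equations is $B=J/V$. By \eqref{eq_sing} and Lemma \ref{lem_E}(1), $\PP(B)\cap\Sing X^\vee$ is finite. Lemma \ref{lem_trans} gives $\Lambda\in\Xi$. Hence $z\in\mathcal G$, a contradiction. \hfill$\Box$

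\medskip

{\it Proof of Corollary \ref{cor_K}.} We argue as Canning--Larson do in genus $9$ \cite{CL1}. The stack $[\Xi/G]$ is open in a Grassmann bundle over $BG$. So its Chow ring is generated by the Chern classes of $V$ and of the universal subbundle. Since we removed a hypersurface, $A^1([\Xi/G])=0$, and twists by line bundles can be ignored.

Up to such twists, the universal subbundle is $\EE^*$, and $\Sym^2V$ is the kernel of $\Sym^2\EE\to\pi_*\omega_\pi^2$. Moreover $\ch_k(\Sym^2V)$ equals $(7+2^{k-1})\ch_k(V)$ plus a polynomial in the lower $\ch_j(V)$. Hence $A^*([\Xi/G])$ is generated by pullbacks of tautological classes. By Theorem \ref{thm_K} and the projection formula, every class supported on $\cK\setminus\cZ$ lies in $[\cK]\cdot R^*$. The determinant of the Wahl map shows that $[\cK]$ is a multiple of $\lambda$. \hfill$\Box$

\subsection{The case of special curves}\label{sec_Z}

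Let $\alpha:C\to\PP^1$ be a cover of degree $k=4$ or $5$, with $A=\alpha^*\cO(1)$. The Casnati--Ekedahl resolution \cite{CE} involves two bundles
$$E_\alpha=\bigoplus\cO(e_i),\qquad F_\alpha=\bigoplus\cO(f_j),$$
whose summands we list in increasing order. The curve lies in $\PP(E_\alpha^*)$. The fibre coordinates $X_i$ restrict to sections of $K+(2-e_i)A$, and these are linearly independent over $\Bbbk=\CC(\PP^1)$.

For $k=4$, the bundles have ranks $3,2$ and degrees $13,13$. The curve is cut out by two quadrics $Q_1,Q_2$, and the coefficient of $X_iX_j$ in $Q_l$ has degree $e_i+e_j-f_l$. For $k=5$, the ranks are $4,5$ and the degrees are $14,28$. The curve is cut out by the five independent Pfaffians of a skew matrix of linear forms $(L_{ij})$, and the coefficient of $X_l$ in $L_{ij}$ has degree $f_i+f_j+e_l-14$.

Call $\alpha$ \emph{good} if all these degrees are at least $-1$. We use two results of Canning--Larson \cite{CL1}.
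\begin{enumerate}
\item[(CL1)] Classes supported on $\M^1_3$ or on the bielliptic locus of $\M_{10}$ are tautological \cite[(1.1), Theorem 1.7 and its proof]{CL1}; see also \cite{CL2}.
\item[(CL2)] Let $\M^\circ\subset\M\setminus\M^1_{k-1}$ be open. If all degree $k$ covers with source in $\M^\circ$ are good, then all classes on $\M^\circ$ supported on $\M^1_k$ are tautological \cite[Theorem 2.4, Lemma 2.8, Proposition 2.9]{CL1}.
\end{enumerate}

\begin{theorem}\label{thm_Z}
Every class on $\M$ supported on $\cZ$ is tautological.
\end{theorem}

{\it Proof of Theorem \ref{thm_Z}.} We begin by locating the covers that are not good.

\begin{lemma}\label{lem_four}
If $C\notin\M^1_3\cup\M^2_7$ and $C$ is not bielliptic, every cover of degree $4$ is good.
\end{lemma}

\begin{proof}
We need $2e_1\ge f_2-1$. We have $2e_1\ge f_1$, since otherwise $C$ contains the section $X_2=X_3=0$. We have $2e_2\ge f_2$, since otherwise $X_3$ divides $Q_2$. If $f_2=7$, then $e_1\ge3$ and we are done.

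If $f_2\ge9$, then $e_2\ge5$ and $e_1+e_3\le8$. So $Q_2$ involves only $X_2$ and $X_3$. Its discriminant has degree $2(f_1-e_1)\le f_1\le4$. Thus $C$ is a double cover of the curve with function field $\Bbbk(X_2/X_3)$, of genus at most $1$. This is excluded.

It remains to exclude $f_2=8$, $e_1=3$. Here $Q_2$ has no $X_1^2$ term, so $Q_2=X_3P'-X_2P$. Let $u\in H^0(B)$ cut out the common zeros of $X_2$ and $X_3$ on $C$. Then on $C$
$$X_3=um,\qquad X_2=um',\qquad P=vm,\qquad P'=vm',$$
with $v\in H^0(B+2A)$. We have $m/m'\notin\Bbbk$, and $v/u\notin\Bbbk$ because $Q_2\ne0$. Put $N=B+2A$. The sections $u\cdot\Sym^2H^0(A)$ and $v$ give $h^0(N)\ge4$. The multiples of $m$ and $m'$ give $h^1(N)\ge(e_3-3)+(e_2-3)=4$.

If either inequality is strict, then $C\in\M^2_7$. Otherwise $N$ has degree $9$ and maps $C$ to a quadric cone. A smooth curve of degree $9$ on a quadric cone has genus $12$, so $N$ is not very ample. Then some $N-p-q$ is a $g^2_7$, a contradiction.
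\end{proof}

\begin{lemma}\label{lem_five}
If $C\notin\M^1_4\cup\M^2_7$, every cover of degree $5$ with $h^0(2A)=3$ is good.
\end{lemma}

\begin{proof}
The hypothesis means that $e_1\ge3$. So $(e_i)$ is $(3,3,3,5)$ or $(3,3,4,4)$, and we need $f_1+f_2\ge10$.

The entries of any nontrivial $\Bbbk$-combination of the rows of $(L_{ij})$ span a space of dimension at least $3$. Otherwise $L_{12}=L_{13}=0$ after a change of basis over $\Bbbk$. One Pfaffian is then $L_{14}L_{23}$. It vanishes on $C$, so one of its factors is zero, contrary to the independence of the Pfaffians.

Suppose $(e_i)=(3,3,3,5)$. If $f_i+f_j\le10$, then $L_{ij}$ is a multiple of $X_4$. Applied to the first row, the observation above gives $f_1+f_4\ge11$. If $f_2+f_3\le10$, the upper left $3\times3$ block is $X_4$ times a skew matrix over $\Bbbk$. A vector in its kernel gives a row with at most two nonzero entries. So $f_2+f_3\ge11$. Hence $f_5\le6$ and $f_1\ge5$, as required.

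Suppose $(e_i)=(3,3,4,4)$ and $f_1+f_2\le9$. Then $L_{12}=0$. So $L_{13},L_{14},L_{15}$ are independent over $\Bbbk$, and $f_1+f_3\ge10$. It follows that $f_2\le2f_1-2$. The $2\times2$ minors of the first two rows are Pfaffians. Thus on $C$ we can write
$$L_{1j}=um_j,\qquad L_{2j}=vm_j\qquad(j=3,4,5),$$
where $u\in H^0(B)$, the $m_j$ have no common zero, and $v/u\notin\Bbbk$. Here $v$ is a section of $N=B+(f_2-f_1)A$, and $m_j$ is a section of $K-N-(12-f_2-f_j)A$. Therefore
$$h^0(N)\ge f_2-f_1+2,\qquad h^1(N)\ge\sum_{j=3}^5(13-f_2-f_j)=11+f_1-2f_2 .$$
The possible pairs $(f_1,f_2)$ are $(2,2),(3,3),(4,4),(3,4),(4,5)$. The first three give a $g^1_4$, and the last two give a $g^2_7$.
\end{proof}

For the remaining curves we use rational surfaces. Let $(S,L,\delta)$ be one of the columns of the following table. Here $H$ is the pullback of the hyperplane class from the plane or from the quadric cone, and $e$ is the exceptional curve.
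$$\begin{array}{c|ccccc}
S&\PP^2&{\bf F}_1&\PP^2&{\bf F}_2&\PP^2\\
L&6H&7H-3e&7H&5H&8H\\ \hline
\delta&0&2&5&6&11\\
-K_S\cdot L&18&18&21&20&24
\end{array}$$
In each case $L$ has arithmetic genus $10+\delta$, and $-K_S\cdot L>2\delta$. Let $\Sigma$ be the reduced variety of maps $\nu:C\to S$, with $C$ of genus $10$, that are birational onto a member of $|L|$ whose singular points all have multiplicity $2$.

\begin{lemma}\label{lem_severi}
The variety $\Sigma$ is smooth and irreducible of dimension $9-K_S\cdot L$. Its Chow ring is generated by the classes $\pi_*(\nu^*\xi\cdot K^c)$ with $\xi\in A^*(S)$.
\end{lemma}

\begin{proof}
The conductor of $\nu(C)$ is a curvilinear scheme $Z$ of length $\delta$. Locally the curve is $y^2=x^n$ and $I_Z=(y,x^{\lfloor n/2\rfloor})$, so $\nu(C)\in|I_Z^2\otimes L|$. On the surface obtained by the $\delta$ blow-ups that resolve $\nu(C)$, we have $C^2=18-K_S\cdot L-2\delta>18$. Hence $H^1(\cO(C))=0$ on that surface, and $H^1(I_Z^2\otimes L)=0$.

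The systems $|I_Z^2\otimes L|$ thus form a projective bundle over an open subset of $\Hilb^\delta(S)$ containing all these conductors. In this bundle, the integral curves of geometric genus $10$ with only double points form an open subset. Such a curve has conductor exactly $Z$. Taking conductors and taking simultaneous normalizations identify this open subset with $\Sigma$. This proves the first assertion.

The ring $A^*(\Hilb^\delta S)$ is generated by the Chern classes of the bundles $N^{[\delta]}$ with fibres $H^0(N|_Z)$, for $N\in\operatorname{Pic}S$. This is proved in \cite{ES} for $\PP^2$. In general it follows from \cite{LQW}, since for toric $S$ the Hilbert scheme has a cell decomposition. So $A^*(\Sigma)$ is generated by these classes and the hyperplane class $\zeta$ of $|L|$.

If $\xi$ is the class of a point, then $\pi_*\nu^*\xi=\zeta$. On $S\times\Sigma$ there is the adjunction sequence
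$$0\to\omega_S\to\omega_S\otimes L\otimes\cO(\zeta)\otimes I_Z\to\nu_*\omega_\pi\to0 .$$
Twist it by line bundles from $S$ and apply Grothendieck--Riemann--Roch. This expresses $\ch N^{[\delta]}$ in terms of the stated classes.
\end{proof}

To push classes forward we use the following construction. Let $\M^\circ\subset\M$ be open. Start with a fibre product of one or two relative symmetric products over $\M^\circ$, with universal divisors $D,D'$. Let $T$ be the algebra generated by the classes $\pi_*(D^aD'^bK^c)$. We allow two operations.
\begin{enumerate}
\item[(a)] Pass to a Grassmann bundle of a vector bundle with Chern classes in $T$, and adjoin to $T$ the Chern classes of the universal subbundle.
\item[(b)] Pass to the reduced zero locus of a section of a vector bundle with Chern classes in $T$, provided it is irreducible of the expected codimension.
\end{enumerate}
Call a stack $Y$ obtained in this way \emph{admissible}. It is proper over $\M^\circ$, and $T\cap[Y]$ pushes forward to tautological classes. Indeed, this holds at the start, as one sees by ordering the points, and both operations preserve it. So if $Y$ is admissible and $A_*(Y)=T\cap[Y]$, all classes supported on the image of $Y$ are tautological on $\M^\circ$.

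Suppose that no curve of $\M^\circ$ has a $g^{r+1}_d$. Let $Y^r_d$ be the locus of $(C,D)$ with $\deg D=d$ and $h^0(D)=r+1$. It is the zero locus, in the Grassmann bundle $G(r,\pi_*\cO_D(D))$, of the natural map from the subbundle to $\EE^*$. So it is admissible if it is irreducible of the expected dimension $27+d+r(d-r)-10r$. The Chern classes of $\mathcal V=\pi_*\cO(D)$ and of $R^1\pi_*\cO(D)$ lie in $T$. If $\M^\circ$ misses $\M^1_{k-1}$, then $Y^1_k$ is a $\PP^1$-bundle over an open part of the Hurwitz stack. It is admissible, of dimension $24$ for $k=4$ and $26$ for $k=5$.

In several steps below we have $Y=[\Sigma^\circ/G']$, with $\Sigma^\circ$ open in $\Sigma$. The group $G'$ changes affine coordinates $x,y$ on $S$, and is an extension of $GL_2$ or ${\bf G}_m^2$ by a unipotent group. The Chern classes of the associated bundles lie in $T$, and $A^*(\Sigma^\circ)$ is the quotient of $A^*(Y)$ by the ideal they generate. The divisor classes of $S$ pull back to combinations of $D$ and $D'$. So Lemma \ref{lem_severi} and induction on the degree give $A^*(Y)=T$. In these steps it remains only to check that the dimension is the expected one.

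We now remove $\cZ$ piece by piece, starting with the loci in (CL1). At each step, $\M^\circ$ is the complement of what has already been removed.

\emph{Step 1: $\M^2_6$.} On $\M^\circ$, every $g^2_6$ embeds the curve as a smooth sextic. A basis $1,x,y$ of $H^0(D)$ gives a point of $\Sigma$. So $Y^2_6=[\Sigma^\circ/G']$, with $G'$ the affine group of the plane. Its dimension is $27-6=21$, as expected.

\emph{Step 2: septics with a triple point.} Every $g^2_7$ is now base point free and birational, with points of multiplicity at most $3$. Let $Y$ be the locus of $(C,D,D')$ with $(C,D)\in Y^1_4$, $\deg D'=3$ and $h^0(D+D')=3$. It is a zero locus in the projectivization of the source of
$$\pi_*\cO_{D'}(D+D')\to R^1\pi_*\cO(D),$$
a map between bundles of ranks $3$ and $7$. Its expected dimension is $24+3+2-7=22$. Take a basis $1,x$ of $H^0(D)$ and a further element $y$ of $H^0(D+D')$. These map $C$ to a septic with a triple point. The strict transform on ${\bf F}_1$ has $\delta=2$, hence only double points. So $Y=[\Sigma^\circ/G']$ has dimension $27-5=22$.

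\emph{Step 3: $\M^2_7$.} The remaining septics have only double points. So $Y^2_7=[\Sigma^\circ/G']$ has dimension $30-6=24$, as expected.

\emph{Step 4: $\M^1_4$.} Apply Lemma \ref{lem_four} and (CL2).

\emph{Step 5: pencils $A$ of degree $5$ with $h^0(2A)\ge4$.} Equality holds, because there is no $g^2_7$. On $Y^1_5$, the space $H^0(2D)/\Sym^2H^0(D)$ is the kernel of
$$\wedge^2\mathcal V\otimes\EE^*\to\mathcal V\otimes R^1\pi_*\cO(D),$$
a map between bundles of ranks $10$ and $12$. So our locus $Y$ is a zero locus of expected dimension $26+9-12=23$. Take a basis $1,x$ of $H^0(D)$ and $y\in H^0(2D)\setminus\Sym^2H^0(D)$. These map $C$ to a curve of degree $10$ on the quadric cone, birationally since $5$ is prime. Projection from a point of multiplicity at least $3$ would give a $g^2_7$. So $Y=[\Sigma^\circ/G']$ has dimension $29-6=23$.

\emph{Step 6: $\M^1_5$.} Apply Lemma \ref{lem_five} and (CL2).

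\emph{Step 7: double covers of plane quartics.} There is now no $g^1_5$. So a $g^2_8$ is either birational with only double points, or a double cover $\varphi:C\to Q$ of a smooth quartic. By Lemma \ref{lem_severi}, the first kind forms an irreducible open subset of $Y^2_8$, of the expected dimension $33-6=27$. Let $Y\subset Y^2_8$ be the locus of the second kind.

Write $\varphi_*\cO_C=\cO_Q\oplus\theta^{-1}$, so that $\deg\theta=5$ and $h^0(\theta)=3$. Let $Y'\to Y$ be the torsor of bases $1,x,y$ of $H^0(D)$. Let $Y''\to Y'$ be the $\PP^2$-bundle of divisors $\Delta\in|\theta|$, with hyperplane class $h$. A point of $Y''$ is given by a scheme $\Delta\in\Hilb^5(\PP^2)$, a quartic $Q\supset\Delta$, and a branch divisor in $|2\Delta|$. Every scheme of length $5$ imposes independent conditions on quartics. So, up to a $\mu_2$-gerbe, $Y''$ is open in a $\PP^7$-bundle over an open subset of a $\PP^9$-bundle over $\Hilb^5(\PP^2)$. Thus $Y$ is irreducible of dimension $26-2-6=18$.

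Every component of $Y^2_8$ has dimension at least $27$, so $Y^2_8$ is irreducible and admissible. The locus $Y$ is the zero locus in $\PP(\Sym^4\mathcal V)$ of $\cO(-1)\to\pi_*\cO(4D)$. Its expected dimension is $27+14-23=18$, so $Y$ is admissible as well.

The ring $A^*(Y'')$ is generated by the hyperplane classes of the two bundles and the Chern classes of the $N^{[5]}$. The hyperplane class of the $\PP^9$-bundle is dual to the line spanned by the equation of $Q$, so it lies in $T$. That of the $\PP^7$-bundle is $-2h$, since $\cO(\Delta)=\theta\otimes\cO(h)$. Let $q$ be the projection of the universal quartic. For $N\in\operatorname{Pic}\PP^2$ we have, in $K$-theory,
\begin{align*}
Rq_*(N\otimes\theta^{-1})&=R\pi_*\varphi^*N-Rq_*N,\\
N^{[5]}&=Rq_*N-Rq_*(N\otimes\theta^{-1})\otimes\cO(-h).
\end{align*}
The first class has Chern character in $T$. Hence $A^*(Y'')$ is generated by $T$ and $h$. The first formula with $N=\cO(1)$, together with Serre duality, shows that the Chern classes of $q_*\theta$ lie in $T$. The projective bundle formula now shows that $T$ generates $A^*(Y')$. It therefore generates $A^*(Y)$.

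\emph{Step 8: $\M^2_8$.} What remains of $Y^2_8$ is $[\Sigma^\circ/G']$, of dimension $27$.

This exhausts $\cZ$, and the theorem follows by excision. The dimension counts also show that $\dim\cZ\le25$, as used in Lemma \ref{lem_W}. \hfill$\Box$

\medskip

{\it Proof of Theorem \ref{thm_main}.} Let $a\in A^*(\M)$. By Theorem \ref{thm_U} and Corollary \ref{cor_K}, the restriction of $a$ to $\M\setminus\cZ$ is tautological. So $a$ differs from a tautological class by a class supported on $\cZ$. That class is tautological by Theorem \ref{thm_Z}. \hfill$\Box$

\begin{remark}
The case $g=11$ remains open. There the hyperplane sections of canonical curves have codimension $6$ in $\mathcal A_9$ \cite[Theorem D]{RO}, so Lemma \ref{lem_open} has no direct analogue.
\end{remark}

\end{document}
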